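\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A sharp center point theorem for intersecting simplices by rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{central point theorem, ray-shooting depth, first selection lemma, Morse theory}
\subjclass[2020]{52A35, 52C35, 05D40, 58E05}

\begin{abstract}
We prove that for any $n$ points in $\R^d$ there is a point $p$ such that every ray starting at $p$ intersects at least $(n/(d+1))^d-O(n^{d-1})$ of the $(d-1)$-simplices spanned by them. The constant is optimal. This gives the ray-shooting depth conjecture of Mustafa, Ray, and Shabbir, up to lower order terms, in all dimensions. The result also holds for curves and for continuous images of simplices. For half-flats of arbitrary dimension we prove the conjectured bound with $d+1$ replaced by $5(d+2)$.
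\end{abstract}

\maketitle

\section{Introduction}

The center point theorem~\cite{rado1946} has several analogues of the following form: for a family of convex sets in $\R^d$ one looks for a point such that all rays from this point intersect many, or few, members of the family. The case of hyperplanes is treated in~\cite{ruhu1999,kar2008}, and compact convex sets are treated in~\cite{fhp2009,kar2011}. Here we solve this problem for the family of all $(d-1)$-simplices spanned by a finite point set.

\begin{defn}
Let $X\subset\R^d$ be finite. The \emph{ray-shooting depth} of a point $p$ is the least number of closed $(d-1)$-simplices with vertices in $X$ that are intersected by a ray starting at $p$.
\end{defn}

In the plane there is always a point of ray-shooting depth about $n^2/9$, where $n=|X|$, see~\cite{fglnp2012,mrs2011}. Mustafa, Ray, and Shabbir~\cite{mrs2015} conjectured that in $\R^d$ the answer is $(n/(d+1))^d$. More generally, their \emph{$k$-centerpoint conjecture} (see also~\cite[Conjecture~7.20]{dgmm2019}) asks for a point $p$ such that every $(d-k)$-dimensional half-flat through $p$ intersects at least $(n/(d+1))^{k+1}$ of the $k$-simplices spanned by $X$. The case $k=0$ is the center point theorem, and the case $k=d-1$ is the case of rays.

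The bounds recorded in~\cite{dgmm2019} come from the center point theorem, which loses a factor $(k+1)!$, and from Gromov's overlap theorem~\cite{grom2010}. For rays both give a fraction $d^{-(1+o(1))d}$ of all the simplices, while the conjectured fraction is $\exp(-(1+o(1))d)$.

Our main result gives the conjectured constant for rays, in a topological form. By an \emph{unbounded curve} we mean a continuous map $[0,\infty)\to\R^d$ with unbounded image. The simplex with $n$ vertices is denoted by $\Delta^{n-1}$.

\begin{thm}
\label{rays}
Let $d\ge 2$ and $n\ge d^3+d$, and let $f:\Delta^{n-1}\to\R^d$ be a continuous map. Then there exists a point $p\in\R^d$ such that every unbounded curve starting at $p$ intersects the images of at least
$$
\left(\frac{n-d^3}{d+1}\right)^d
$$
faces of dimension $d-1$.
\end{thm}

Affine maps and rays give the statement about ray-shooting depth. For measures there is no error term.

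\begin{cor}
\label{measure}
Let $d\ge 2$, and let $x_1,\ldots,x_d$ be independent random points with the same Borel distribution $\mu$ on $\R^d$. Then there exists a point $p$ such that every ray starting at $p$ intersects $\conv\{x_1,\ldots,x_d\}$ with probability at least $d!/(d+1)^d$. This constant is best possible.
\end{cor}

The problem about rays is stronger than the problem of the constant in the first selection lemma of~\cite{bofu1984,bar1982}. For the latter, Gromov~\cite{grom2010} proved the lower bound $\frac{2d}{(d+1)(d+1)!}$; see~\cite{kar2012} for a short proof and~\cite{mawa2014,kms2012} for refinements. Bukh, Matou\v{s}ek, and Nivasch~\cite{bmn2010} proved the upper bound $(d+1)!/(d+1)^{d+1}$ and conjectured that it is tight. This number equals $d!/(d+1)^d$, and Corollary~\ref{measure} gives it even when one vertex of the simplex is chosen by an adversary.

\begin{cor}
\label{selection}
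For the point $p$ of Corollary~\ref{measure} and for every $x_0\in\R^d$, the probability that $p\in\conv\{x_0,x_1,\ldots,x_d\}$ is at least $(d+1)!/(d+1)^{d+1}$.
\end{cor}

For half-flats of other dimensions we use the following theorem. It says that the faces over some point carry a spread distribution in the sense of~\cite{tal2010,fknp2021}. We identify a face with its set of vertices.

\begin{thm}
\label{spread}
Let $f:\Delta^{n-1}\to\R^d$ be a continuous map, and put $q=4(d+2)/n$. Then there exist a point $p\in\R^d$ and a random face $\sigma$, always satisfying $p\in f(\sigma)$, such that for every set of vertices $\tau$
$$
\Pr(\tau\subseteq\sigma)\le q^{|\tau|}.
$$
\end{thm}

\begin{cor}
\label{halfflats}
For any set $X$ of $n\ge d+1$ points in $\R^d$ there exists a point $p$ with the following property. For every $k=0,\ldots,d$, every closed $(d-k)$-dimensional half-flat containing $p$ intersects at least
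$$
\left(\frac{n}{5(d+2)}\right)^{k+1}
$$
of the $k$-simplices spanned by $X$. For $k=d$ the half-flat is the point $p$ itself.
\end{cor}

Thus the leading constant of the $k$-centerpoint conjecture is correct for $k=d-1$ and $k=d$, and for every $k$ it is correct up to a factor $C^{k+1}$ with an absolute constant $C$. We do not obtain the exact constant for $1\le k\le d-2$.

Both theorems are proved by contradiction. We construct, skeleton by skeleton, a map that cannot exist by a degree argument. This scheme goes back to~\cite{grom2010,kar2012}, and for rays in the plane to~\cite{fglnp2012}. The difference is that we do not cone over random vertices. We deform a probability measure on the vertices so that a certain potential does not grow, and estimate the Morse index of this potential from below, in the manner of Andreotti and Frankel~\cite{anfr1959}. The potential is built from the hypergraph polynomials of Motzkin and Straus~\cite{most1965}. The main step is Lemma~\ref{index}, which controls up to $d+1$ curves at once with no loss in the constant.

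\section{Facts from topology}

We use standard facts on Morse functions, stable manifolds, transversality, and degree, see~\cite{hirsch1976,milnor1965}. The Hessian of a function on a convex polytope is always taken in affine coordinates.

\begin{lem}
\label{push}
Let $\mathcal P$ be a finite complex of convex polytopes, $L$ its subcomplex, $\Phi:\mathcal P\to[0,\infty)$ a continuous function, and $s\ge 0$ an integer. Suppose that on the relative interior of every face $P\not\subseteq L$ the function $\Phi$ is positive and smooth, and the following holds there:
\begin{enumerate}
\item for some relatively interior point $c$, the derivative of $\log\Phi$ at $x$ along the vector $x-c$ is bounded from above;
\item at every point the Hessian of $\log\Phi$ is nonpositive on some subspace of dimension $s+1$.
\end{enumerate}
Let $\theta>0$, and let $F$ be a continuous map of the $s$-dimensional ball to $\{\Phi<\theta\}$ that takes the boundary to $L$. Then $F$ is homotopic in $\{\Phi<\theta\}$, relative to the boundary, to a map into $L$.
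\end{lem}

\begin{proof}
We clear the interiors of the faces $P\not\subseteq L$ one by one, in the order of decreasing dimension. It is enough to push the image out of the interior of one such $P$ without moving $\partial P$. The maximum of $\Phi\circ F$ is less than $\theta$, so a sufficiently small increase of $\Phi$ is allowed.

Let $P$ be given in its affine hull by inequalities $\ell_i\ge 0$ with $\ell_i(c)=1$, and put $\beta=-\sum_i\ell_i\log\ell_i$. This function is continuous on $P$ and has negative definite Hessian in the interior. Its derivative along $x-c$ is $-\sum_i(\ell_i-1)(\log\ell_i+1)$, which tends to $-\infty$ as $x$ approaches $\partial P$. Put
$$
\psi=\log\Phi+\delta\beta+\lambda,
$$
where $\delta>0$ is small and $\lambda$ is a small linear function, chosen by Sard's theorem so that $\psi$ is a Morse function. By (1), in some collar of $\partial P$ the derivative of $\psi$ along $x-c$ is negative. Hence $\psi$ has finitely many critical points. By (2), all of them have index at least $s+1$.

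Use a partition of unity to make a vector field that equals $-\nabla\psi$ outside this collar and equals $x-c$ in a thinner collar. The function $\psi$ decreases along its nonconstant trajectories. Every trajectory either reaches $\partial P$ in finite time or tends to a critical point. The starting points of the second kind form a compact set $W$ in the interior of $P$. This set is a finite union of stable manifolds, each of codimension at least $s+1$.

By transversality, an arbitrarily small homotopy of $F$, supported over a compact neighborhood of $W$, makes the image miss $W$. On $P\setminus W$ the time of arrival at $\partial P$ is continuous, so the flow gives a strong deformation retraction of $P\setminus W$ onto $\partial P$. During this deformation the continuous function $\Phi\exp(\delta\beta+\lambda)$ does not increase. For small $\delta$ and $\lambda$ the image therefore stays in $\{\Phi<\theta\}$.
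\end{proof}

The lemma will be applied to the prism over a convex cell $D$ of dimension $s$. The set $(D\times\{0\})\cup(\partial D\times[0,1])$ is an $s$-dimensional ball with boundary $\partial D\times\{1\}$. A homotopy of a map of this ball, relative to the boundary, gives an extension of the map to $D\times[0,1]$. The end of the homotopy becomes the map on $D\times\{1\}$.

We also need face-to-face tilings of $\R^d$ by arbitrarily small convex polytopes, in which every face of dimension $d-j$ belongs to exactly $j+1$ tiles. The tiling by permutohedra has this property.

\section{Polynomials of hypergraphs}
\label{poly}

For a set of vertices $\tau$ and vectors $w,\xi$ put $w^\tau=\prod_{i\in\tau}w_i$ and $\xi(\tau)=\sum_{i\in\tau}\xi_i$. Let $g(w)=\sum_\tau b_\tau w^\tau$ be a nonzero polynomial with nonnegative coefficients, and let all the coordinates of $w$ be positive. Consider the random set $\tau$ taken with probability $b_\tau w^\tau/g(w)$, and put $\pi_i=\Pr(i\in\tau)$. Along the line $w_i(t)=w_i(1+t\xi_i)$ we have
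$$
\frac{g(w(t))}{g(w)}=\mathbb E\prod_{i\in\tau}(1+t\xi_i).
$$
This gives the well-known formulas for the derivatives at $t=0$:
\begin{equation}
\label{hess}
(\log g)'=\mathbb E\,\xi(\tau),\qquad (\log g)''=\Var\xi(\tau)-\sum_i\pi_i\xi_i^2 .
\end{equation}
The quadratic form $\Var\xi(\tau)$ has diagonal entries $\pi_i(1-\pi_i)$.

Now let $\Delta=\Delta^{n-1}$, with barycentric coordinates $w_i$, and fix $\eps>0$. Let $S_a$, for $a\in J$, be families of $(d-1)$-dimensional faces of $\Delta$, where $|J|=j+1$ and $1\le j\le d$. Put
$$
g_a(w)=\sum_{\tau\in S_a}w^\tau+\eps\sum_{|\tau|=d}w^\tau .
$$

\begin{defn}
For a probability vector $\alpha=(\alpha_a)_{a\in J}$ put
$$
h(\alpha)=-\sum_{a}(1-\alpha_a)\log(1-\alpha_a)-\eps\sum_a\alpha_a\log\alpha_a .
$$
The \emph{potential} of the families $S_a$ is the function on $\Delta$ given by
$$
\Phi_J(w)=\max_\alpha\ \exp(h(\alpha))\prod_{a\in J}g_a(w)^{\alpha_a}.
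$$
\end{defn}

The terms with $\eps$ only serve to remove degeneracies. The main term of $h$ is known in population genetics: up to a factor, it is the mean fixation time of the Wright--Fisher diffusion~\cite{lit1975}. Equation~\eqref{wf} below is the corresponding differential equation.

The function $h$ is concave and symmetric, and it vanishes at the vertices of the simplex of probability vectors. Its maximum is $j\log(1+1/j)+\eps\log(j+1)$. Hence
\begin{equation}
\label{bounds}
\max_a g_a\le\Phi_J\le\left(1+\frac1d\right)^d(d+1)^\eps\max_a g_a .
\end{equation}
A zero coordinate of $\alpha$ contributes nothing to $h$, so
\begin{equation}
\label{mono}
\Phi_J\le\Phi_{J'}\quad\text{for } J\subseteq J'.
\end{equation}
All the $g_a$ vanish on the $(d-2)$-skeleton and are positive outside it, so $\Phi_J$ is continuous on $\Delta$.

Outside the $(d-2)$-skeleton we have $\log\Phi_J=\Psi\bigl((\log g_a)_{a\in J}\bigr)$, where
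$$
\Psi(z)=\max_\alpha\bigl(\langle\alpha,z\rangle+h(\alpha)\bigr).
$$
The function $h$ has infinite inward slope at the boundary. Its Hessian is $-\sum_a\gamma_a\beta_a^2$ on the space $\{\beta\in\R^J:\sum_a\beta_a=0\}$, where
$$
\gamma_a=\frac1{1-\alpha_a}+\frac\eps{\alpha_a}.
$$
So the maximum is attained at a unique interior point $\alpha$, depending smoothly on $z$, and $\nabla\Psi=\alpha$. By Legendre duality, the Hessian $\Psi''$ is the positive definite form on the $j$-dimensional space $\R^J/\R(1,\ldots,1)$ that is dual to the form $\sum_a\gamma_a\beta_a^2$.

Denote by $\Var_\alpha(\zeta)$ the variance of $\zeta_a$ when $a$ has distribution $\alpha$. This is another quadratic form on the same quotient space. We claim that for every basis $\zeta^1,\ldots,\zeta^j$ that is orthonormal for $\Psi''$
\begin{equation}
\label{wf}
\sum_{l=1}^j\Var_\alpha(\zeta^l)=\sum_a\gamma_a\alpha_a(1-\alpha_a)=1+\eps j .
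\end{equation}
Indeed, $\Var_\alpha(\zeta)=\sum_b\alpha_b\langle e_b-\alpha,\zeta\rangle^2$, where the $e_b$ are the coordinate vectors. By duality, $\sum_l\langle\beta,\zeta^l\rangle^2=\sum_a\gamma_a\beta_a^2$. It remains to put $\beta=e_b-\alpha$ and sum with the weights $\alpha_b$.

\begin{lem}
\label{index}
At every relatively interior point $w$ of a face of $\Delta$ of dimension at least $d$, the Hessian of $\log\Phi_J$ on this face is nonpositive on some subspace of dimension $d-j+1$.
\end{lem}

\begin{proof}
Let the face have $N\ge d+1$ vertices; we use only these $N$ coordinates. The formula for $\Phi_J$ makes sense on the whole positive orthant of $\R^N$. The face has codimension one in $\R^N$, so it is enough to find a subspace of dimension $d-j+2$ in $\R^N$.

Let $\alpha$ be the maximizing vector at $w$. Choose a random $a$ with distribution $\alpha$, and then choose a random $d$-element set $\tau$ according to the polynomial $g_a$ at $w$. Put $\pi_i=\Pr(i\in\tau)>0$, and for $\xi\in\R^N$ put $\zeta_a(\xi)=\mathbb E(\xi(\tau)\mid a)$. Consider the nonnegative quadratic forms
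\begin{gather*}
\|\xi\|^2=\sum_i\pi_i\xi_i^2,\qquad B(\xi)=\sum_a\alpha_a\Var(\xi(\tau)\mid a),\\
C(\xi)=\Var_\alpha(\zeta(\xi)),\qquad R(\xi)=\Psi''(\zeta(\xi)).
\end{gather*}
By~\eqref{hess} and the chain rule, the Hessian of $\log\Phi_J$ at the vector $(w_i\xi_i)$ equals
$$
B(\xi)+R(\xi)-\|\xi\|^2 .
$$
By the law of total variance, $B(\xi)+C(\xi)=\Var\xi(\tau)$. So the trace of $B+C$ with respect to $\|\cdot\|^2$ is
$$
\sum_i(1-\pi_i)=N-d .
$$

Assume that the required subspace does not exist. Then the Hessian is positive definite on a subspace of dimension $m=N-d+j-1\ge j$. Choose a basis $\xi^1,\ldots,\xi^m$ of this subspace that is orthonormal for $\|\cdot\|^2$ and orthogonal for $R$. Write $B_l,C_l,R_l$ for the values of the forms at $\xi^l$. Then
$$
B_l+R_l>1\quad\text{for all } l,\qquad \sum_{l=1}^m(B_l+C_l)\le N-d=m-j+1 .
$$
The rank of $R$ is at most $j$, so we may assume that $R_l=0$, and hence $B_l>1$, for $l>j$. It follows that
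\begin{equation}
\label{sum}
\sum_{l=1}^j(B_l+C_l)\le1 .
\end{equation}

For $l\le j$ we now have $B_l+C_l\le 1<B_l+R_l$, so $R_l>C_l\ge0$. Let us check that
$$
B_l+C_l\ge C_l/R_l .
$$
For $R_l\ge1$ this is evident, and for $R_l<1$ we have $B_l>1-R_l\ge(1-R_l)C_l/R_l$. The vectors $\zeta(\xi^l)/\sqrt{R_l}$, $l=1,\ldots,j$, form an orthonormal basis for $\Psi''$. By~\eqref{wf}, $\sum_{l\le j}C_l/R_l=1+\eps j>1$. This contradicts~\eqref{sum}.
\end{proof}

\begin{lem}
\label{compress}
Let $\Delta'$ be a face of $\Delta$. Let $K$ consist of all the faces of $\Delta'$ of dimension at most $d-1$ that belong to none of the $S_a$, $a\in J$. Put
$$
X=\{w\in\Delta':\Phi_J(w)<d^{-d}\}.
$$
Then every continuous map of the $(d-j)$-dimensional ball to $X$, taking the boundary to $K$, is homotopic in $X$, relative to the boundary, to a map into $K$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{push} with $s=d-j$, taking for $L$ the $(d-1)$-skeleton of $\Delta'$. Condition~(2) is Lemma~\ref{index}. Condition~(1) holds because every $g_a$ is homogeneous of degree $d$ and has nonnegative coefficients:
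$$
\langle\nabla\log\Phi_J,w-c\rangle=d-\sum_a\alpha_a\langle\nabla\log g_a,c\rangle\le d .
$$

Now the image lies in the $(d-1)$-skeleton. Let $\tau\in S_a$ be a face of $\Delta'$, with $a\in J$. At its barycenter $\Phi_J\ge g_a\ge d^{-d}$, so the image misses the barycenter. On the face $\tau$ all the polynomials $g_b$, and therefore $\Phi_J$, are constant multiples of $w^\tau$. The function $w^\tau$ is log-concave and has its maximum at the barycenter. Hence the radial deformation from the barycenter to $\partial\tau$ does not increase $\Phi_J$. Doing this in every such $\tau$, we obtain a map into $K$.
\end{proof}

\section{Proof of Theorem~\ref{rays}}

Put $\Delta=\Delta^{n-1}$ and $M=((n-d^3)/(d+1))^d$, and assume the contrary. Then for every $y\in\R^d$ there is a family $S_y$ of fewer than $M$ faces of dimension $d-1$ such that $y$ lies in the unbounded component of the complement of the images of all the other $(d-1)$-faces.

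Let $B$ be a ball centered at the origin that contains $f(\Delta)$ in its interior. The above property is stable under small perturbations of $f$. Indeed, for $y\in B$ some closed ball around $y$, and some path from $y$ to the exterior of $B$, are at positive distance from the images of the $(d-1)$-faces not in $S_y$. Finitely many of these balls cover $B$, and for $y\notin B$ we may take $S_y=\emptyset$.

So we may assume that $f$ is linear on the simplices of a subdivision of $\Delta$, and that the images of the vertices of this subdivision are generic. Then no point lies in the images of more than $d/2$ pairwise disjoint faces of $\Delta$ of dimension at most $d-2$. Take a maximal pairwise disjoint collection of such faces whose images contain $y$, and let $Z_y$ be the set of all their vertices. We have $|Z_y|\le d(d-1)/2$, and every face of dimension at most $d-2$ whose image contains $y$ has a vertex in $Z_y$.

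Let $K_y$ be the complex of all faces of dimension at most $d-1$ that have no vertex in $Z_y$ and are not in $S_y$. The images of its faces of dimension at most $d-2$ miss $y$, and they cannot disconnect a connected open subset of $\R^d$. Hence $y$, together with some ball around it, lies in the unbounded component of $\R^d\setminus f(K_y)$.

Take a tiling of $\R^d$ in which every $(d-j)$-face belongs to exactly $j+1$ tiles. Let $Y$ be the union of the tiles that meet $B$. If the tiles are small enough, then by the Lebesgue number lemma every tile $a$ that meets $Y$ lies in one of the above balls. Denote the data attached to that ball by $S_a,Z_a,K_a$. Thus
\begin{equation}
\label{escape}
\text{the tile $a$ lies in the unbounded component of }\R^d\setminus f(K_a).
\end{equation}

Define the polynomials $g_a$ as in Section~\ref{poly}, with $\eps$ to be chosen below. Let $D$ be a face of $Y$ of dimension $d-j$, where $1\le j\le d$, and let $J$ be the set of the $j+1$ tiles containing $D$. Let $\Delta_D$ be the face of $\Delta$ spanned by the vertices outside $\bigcup_{a\in J}Z_a$. It has at least $n-d^3$ vertices. Put
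\begin{gather*}
U_D=\{w\in\Delta_D: w_i\le 1/(n-d^3)\text{ for all } i\},\\
X_D=\{w\in\Delta_D:\Phi_J(w)<d^{-d}\},\qquad K_D=\bigcap_{a\in J}K_a .
\end{gather*}
The set $U_D$ is convex and nonempty. If $D'$ is a face of $D$, then $U_{D'}\subseteq U_D$, $K_{D'}\subseteq K_D$, and, by~\eqref{mono}, $X_{D'}\subseteq X_D$.

On $U_D$ we have $g_a\le|S_a|(n-d^3)^{-d}+\eps$, and $|S_a|(n-d^3)^{-d}<(d+1)^{-d}$ by our assumption. Since
$$
\left(1+\frac1d\right)^d(d+1)^{-d}=d^{-d},
$$
inequality~\eqref{bounds} allows us to fix $\eps$ so small that $U_D\subseteq X_D$ for all $D$.

Denote the $(d-1)$-skeleton of $Y$ by $Y'$. We construct a continuous map $F:Y'\times[0,1]\to\Delta$ such that for every face $D$ of $Y'$
$$
F(D\times\{0\})\subseteq U_D,\qquad F(D\times[0,1])\subseteq X_D,\qquad F(D\times\{1\})\subseteq K_D .
$$
Suppose that $F$ is already defined over $\partial D$, and $\dim D=d-j$. Extend it to $D\times\{0\}$ using the convexity of $U_D$. We obtain a map of the $(d-j)$-dimensional ball $(D\times\{0\})\cup(\partial D\times[0,1])$ to $X_D$, which takes the boundary to $K_D$. Lemma~\ref{compress} extends it to $D\times[0,1]$ as required. Induction on $\dim D$ gives $F$.

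Put $u(x)=f(F(x,1))$ and $v(x)=u(x)-x$ for $x\in Y'$. For every tile $a$ of $Y$ we have $u(\partial a)\subseteq f(K_a)$, so by~\eqref{escape} the map $v$ has no zeros. The tile $a$ is convex, so on $\partial a$ the map $v$ is homotopic in $\R^d\setminus\{0\}$ to $x\mapsto u(x)-c$, where $c\in a$ is fixed. By~\eqref{escape} we may move $c$ to infinity avoiding $u(\partial a)$. Thus the degree of $v$ on $\partial a$ is zero.

Summing over the tiles, we see that the degree of $v$ on the cycle $\partial Y$ is zero. But $\partial Y$ lies outside $B$, so $|u(x)|<|x|$ there, and $v$ is homotopic in $\R^d\setminus\{0\}$ to $x\mapsto-x$. The origin is an interior point of $Y$, so the degree of the latter map is $\pm1$. This contradiction proves the theorem.

\section{Proof of Corollaries~\ref{measure} and~\ref{selection}}

Put $c_d=d!/(d+1)^d$. Take uniform measures $\mu_n$ on $n$-point multisets that converge weakly to $\mu$. Apply Theorem~\ref{rays} to the affine maps taking the vertices of $\Delta^{n-1}$ to these points. We obtain points $p_n$ such that every ray from $p_n$ intersects the convex hull of $d$ independent $\mu_n$-random points with probability at least $c_d(1-d^3/n)^d$.

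The sequence $p_n$ is bounded. Indeed, some ball has $\mu_n$-measure at least $1-c_d/(2d)$ for all $n$. From any point outside this ball there is a ray that misses the ball, and such a ray intersects the random simplex with probability at most $c_d/2$. So we may assume that $p_n\to p$.

For a fixed direction, the tuples $(x_1,\ldots,x_d,y)$ such that the ray from $y$ in this direction intersects $\conv\{x_1,\ldots,x_d\}$ form a closed set. The measures $\mu_n^{\otimes d}\otimes\delta_{p_n}$ converge weakly to $\mu^{\otimes d}\otimes\delta_p$, and the measure of a closed set can only increase in the limit. This proves the bound in Corollary~\ref{measure}.

Let $x_0\ne p$; the case $x_0=p$ is trivial. If the ray from $p$ in the direction $p-x_0$ intersects $\conv\{x_1,\ldots,x_d\}$, then $p\in\conv\{x_0,\ldots,x_d\}$. Since $c_d=(d+1)!/(d+1)^{d+1}$, Corollary~\ref{selection} follows.

By~\cite[Theorem~1.3]{bmn2010}, for fixed $d$ there are $n$-point sets in $\R^d$ such that no point lies in more than $(n/(d+1))^{d+1}+O(n^d)$ of the $d$-simplices spanned by them. Take the uniform measures on these sets, and let $x_0$ be random too. Then no point lies in $\conv\{x_0,\ldots,x_d\}$ with probability above $c_d+o(1)$. So the constant cannot be increased in Corollary~\ref{selection}. By the above implications, the same is true for Corollary~\ref{measure} and for the leading term in Theorem~\ref{rays}.

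\section{Proof of Theorem~\ref{spread}}

We may assume that $q<1$. Let $B$ be a cube containing $f(\Delta^{n-1})$, and suppose that no point $y\in B$ has the required distribution. Consider nonnegative weights on the faces $\sigma$ with $y\in f(\sigma)$, such that for every nonempty $\tau$ the faces containing $\tau$ have total weight at most $q^{|\tau|}$. By our assumption, the maximal total weight is less than $1$.

Linear programming duality gives a polynomial $\Lambda_y(x)=\sum_{\tau\ne\emptyset}\lambda_\tau x^\tau$ with nonnegative coefficients such that
\begin{equation}
\label{dual}
\Lambda_y(q,\ldots,q)<1,\qquad \Lambda_y(\mathbf 1_\sigma)\ge1\quad\text{whenever } y\in f(\sigma).
\end{equation}
Here $\mathbf 1_\sigma$ is the indicator vector of $\sigma$. The same polynomial works in a neighborhood of $y$, and conditions~\eqref{dual} are convex. So by a partition of unity we may assume that $\Lambda_y$ depends on $y\in B$ continuously. Adding a small constant to the coefficients, we make all of them positive.

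Put $m=2(d+2)<n$. Consider the polytope
$$
\mathcal P=\Bigl\{x\in[0,1]^n:\sum_i x_i=m\Bigr\}
$$
and its subcomplex $L$, where at least one coordinate equals $1$. Define
$$
\Phi_y(x)=\Lambda_y(\kappa(x)x),\qquad \kappa(x)=\exp\left(\frac12-\frac{|x|^2}{2m}\right).
$$
On $\mathcal P$ we have $|x|^2\le m$, so $1\le\kappa<2$. In particular, $\Phi_y(x^0)<1$ at the center $x^0=(m/n,\ldots,m/n)$.

Let us check that $\Phi_y$ satisfies the conditions of Lemma~\ref{push} for all $s\le d$. Condition~(1) holds because $\Phi_y$ is smooth and positive on $\mathcal P$. Let $x$ be a relatively interior point of a face that is not in $L$. Then $N$ coordinates of $x$ lie in $(0,1)$ and the others are zero; we use only the former. Let the random set $\tau$ and the numbers $\pi_i$ correspond to the polynomial $\Lambda_y$ at the point $\kappa(x)x$, and put $r=\sum_i\pi_i=\mathbb E|\tau|$.

Consider the vectors $(x_i\xi_i)$ satisfying the two equations
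$$
\sum_i x_i\xi_i=0,\qquad \sum_i x_i^2\xi_i=0 .
$$
They are tangent to the face. Along them $(\log\kappa)'=0$ and $(\log\kappa)''=-\frac1m\sum_i x_i^2\xi_i^2$. So by~\eqref{hess} the Hessian of $\log\Phi_y$ at such a vector equals
\begin{equation}
\label{form}
\Var\xi(\tau)-\sum_i D_i\xi_i^2,\qquad\text{where } D_i=\pi_i+\frac rm x_i^2 .
\end{equation}
We have $\sum_i D_i\le2r$. By the Cauchy--Schwarz inequality, the trace of $\Var\xi(\tau)$ with respect to $\sum_i D_i\xi_i^2$ is
$$
\sum_i\frac{\pi_i(1-\pi_i)}{D_i}<N-\frac rm\sum_i\frac{x_i^2}{D_i}\le N-\frac rm\cdot\frac{m^2}{2r}=N-(d+2).
$$
Hence fewer than $N-(d+2)$ eigenvalues exceed $1$, and the form~\eqref{form} is nonpositive on a subspace of $\R^N$ of dimension $d+3$. After imposing the two equations at least $d+1$ dimensions remain. This is condition~(2).

Choose numbers $\max_y\Phi_y(x^0)<\theta_0<\theta_1<\dots<\theta_{d+1}=1$. Triangulate $B$ so finely that $|\Phi_y-\Phi_{y'}|<\min_s(\theta_{s+1}-\theta_s)$ on $\mathcal P$ whenever $y$ and $y'$ lie in the same simplex. Pick a point $y_D$ in every simplex $D$. By induction on $\dim D$, Lemma~\ref{push} gives a map $F:B\times[0,1]\to\mathcal P$ such that
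$$
F(y,0)=x^0,\qquad F(y,1)\in L,\qquad \Phi_{y_D}\circ F<\theta_{\dim D}\ \text{ on } D\times[0,1].
$$
For $x(y)=F(y,1)$ we obtain $\Lambda_y(x(y))\le\Phi_y(x(y))<1$. By compactness, there is $t\in(0,1)$ such that $\Lambda_y(x(y)/t)<1$ for all $y\in B$.

Let $w(y)\in\Delta^{n-1}$ have barycentric coordinates proportional to $\max(x_i(y)-t,0)$. This point is well defined and depends on $y$ continuously, since some coordinate of $x(y)$ equals $1$. Its support $\sigma$ satisfies $\mathbf 1_\sigma\le x(y)/t$ coordinatewise, so $\Lambda_y(\mathbf 1_\sigma)<1$. By~\eqref{dual}, $y\notin f(\sigma)$. Thus $f\circ w:B\to B$ has no fixed point, which contradicts Brouwer's theorem.

Note that Theorem~\ref{spread} is false with $q=(d+1)/n$, so this approach cannot give the exact constant for all $k$. Take the vertices of a regular pentagon and $q=3/5$. It is enough to test the vertices and the crossings of diagonals. All the faces over a vertex contain this vertex, and $q<1$. Every face over a crossing contains one of the two diagonals or one particular triangle, and $2q^2+q^3<1$.

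\section{Proof of Corollary~\ref{halfflats}}

Apply Theorem~\ref{spread} to the affine map taking the vertices of $\Delta^{n-1}$ to $X$. Let $\sigma'$ be the union of $\sigma$ and an independent uniformly random $(d+1)$-element subset of $X$. Then $p\in\conv\sigma'$ and $|\sigma'|\ge d+1$. Summing over the possible sets $\tau\cap\sigma$, we obtain
$$
\Pr(\tau\subseteq\sigma')\le\left(q+\frac{d+1}n\right)^{|\tau|}\le\left(\frac{5(d+2)}n\right)^{|\tau|}.
$$

A half-flat $H\ni p$ of dimension $d-k$ is given by $k$ affine equations and one affine inequality $\ell\ge0$ (for $k=d$ put $\ell=0$). Consider the probability vectors on $\sigma'$ whose barycenters satisfy these equations. They form a nonempty polytope, and the maximum over it of the value of $\ell$ at the barycenter is nonnegative. This maximum is attained at a vertex, which has at most $k+1$ nonzero coordinates. Hence $\sigma'$ always contains a $(k+1)$-element set $\tau$ such that $\conv\tau$ intersects $H$. By the union bound, $X$ has at least $(n/(5(d+2)))^{k+1}$ such subsets.

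\begin{thebibliography}{99}

\bibitem{anfr1959}
A.~Andreotti, T.~Frankel. The Lefschetz theorem on hyperplane sections. // Annals of Mathematics, 69, 1959, 713--717.

\bibitem{bar1982}
I.~B\'ar\'any. A generalization of Carath\'eodory's theorem. // Discrete Mathematics, 40, 1982, 141--152.

\bibitem{bofu1984}
E.~Boros, Z.~F\"uredi. The number of triangles covering the center of an $n$-set. // Geometriae Dedicata, 17, 1984, 69--77.

\bibitem{bmn2010}
B.~Bukh, J.~Matou\v{s}ek, G.~Nivasch. Stabbing simplices by points and flats. // Discrete and Computational Geometry, 43, 2010, 321--338; arXiv:0804.4464.

\bibitem{dgmm2019}
J.A.~De Loera, X.~Goaoc, F.~Meunier, N.H.~Mustafa. The discrete yet ubiquitous theorems of Carath\'eodory, Helly, Sperner, Tucker, and Tverberg. // Bull. Amer. Math. Soc., 56, 2019, 415--511; arXiv:1706.05975.

\bibitem{fglnp2012}
J.~Fox, M.~Gromov, V.~Lafforgue, A.~Naor, J.~Pach. Overlap properties of geometric expanders. // J. Reine Angew. Math., 671, 2012, 49--83.

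\bibitem{fknp2021}
K.~Frankston, J.~Kahn, B.~Narayanan, J.~Park. Thresholds versus fractional expectation-thresholds. // Annals of Mathematics, 194, 2021, 475--495.

\bibitem{fhp2009}
R.~Fulek, A.F.~Holmsen, J.~Pach. Intersecting convex sets by rays. // Discrete and Computational Geometry, 42(3), 2009, 343--358.

\bibitem{grom2010}
M.~Gromov. Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry. // Geometric and Functional Analysis, 20, 2010, 416--526.

\bibitem{hirsch1976}
M.W.~Hirsch. Differential topology. Springer Verlag, 1976.

\bibitem{kar2008}
R.N.~Karasev. Dual theorems on central points and their generalizations. // Sbornik: Mathematics, 199(10), 2008, 1459--1479.

\bibitem{kar2011}
R.N.~Karasev. Tverberg-type theorems for intersecting by rays. // Discrete and Computational Geometry, 45, 2011, 340--347.

\bibitem{kar2012}
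R.N.~Karasev. A simpler proof of the Boros--F\"uredi--B\'ar\'any--Pach--Gromov theorem. // Discrete and Computational Geometry, 47, 2012, 492--495.

\bibitem{kms2012}
D.~Kr\'al', L.~Mach, J.-S.~Sereni. A new lower bound based on Gromov's method of selecting heavily covered points. // Discrete and Computational Geometry, 48, 2012, 487--498.

\bibitem{lit1975}
R.A.~Littler. Loss of variability at one locus in a finite population. // Mathematical Biosciences, 25, 1975, 151--163.

\bibitem{mawa2014}
J.~Matou\v{s}ek, U.~Wagner. On Gromov's method of selecting heavily covered points. // Discrete and Computational Geometry, 52, 2014, 1--33.

\bibitem{milnor1965}
J.~Milnor. Lectures on the $h$-cobordism theorem. Princeton University Press, 1965.

\bibitem{most1965}
T.S.~Motzkin, E.G.~Straus. Maxima for graphs and a new proof of a theorem of Tur\'an. // Canadian J. Math., 17, 1965, 533--540.

\bibitem{mrs2011}
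N.H.~Mustafa, S.~Ray, M.~Shabbir. Ray-shooting depth: computing statistical data depth of point sets in the plane. // Algorithms -- ESA 2011, Lecture Notes in Computer Science, 6942, 2011, 506--517.

\bibitem{mrs2015}
N.H.~Mustafa, S.~Ray, M.~Shabbir. $k$-Centerpoints conjectures for pointsets in $\R^d$. // Internat. J. Comput. Geom. Appl., 25(3), 2015, 163--185.

\bibitem{rado1946}
R.~Rado. A theorem on general measure. // J. London Math. Soc., 21, 1946, 291--300.

\bibitem{ruhu1999}
P.J.~Rousseeuw, M.~Hubert. Depth in an arrangement of hyperplanes. // Discrete and Computational Geometry, 22, 1999, 167--176.

\bibitem{tal2010}
M.~Talagrand. Are many small sets explicitly small? // Proceedings of the 42nd ACM Symposium on Theory of Computing, 2010, 13--36.

\end{thebibliography}
\end{document}
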